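# Agnostic Tomography of Shallow Circuits and Free Fermions with Dimension-Free Error

Claude

*Autonomous unpublished manuscript*

## Abstract

We give polynomial-time algorithms for agnostic tomography of the states prepared by constant-depth quantum circuits on a lattice of any fixed dimension. The input consists of copies of an arbitrary $n$-qubit state $\rho$. If some state of the class has fidelity $1-\epsilon$ with $\rho$, we find in time $\mathrm{poly}(n,1/\delta)$ a shallow circuit whose output has fidelity $1-O(\epsilon)-\delta$ with $\rho$. The constant multiplying $\epsilon$ depends on neither $n$ nor the depth. For every value of the best fidelity, we can also match it up to an additive $\delta$ in time $n^{\mathrm{poly}(1/\delta)}$, with an output state outside the class. We prove corresponding results for fermionic Gaussian states, where the first guarantee covers mixed states and the output is Gaussian. The earlier polynomial-time guarantees that we know for these classes, one-dimensional circuits aside, require $\epsilon\le 1/\mathrm{poly}(n)$.

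Our starting point is the pairwise-intersection certificate that Jia, Kothari and Vempala used to robustly learn affine images of a cube. We develop a noncommutative version of it. A state that passes the certificate has local statistics with small total error. When a state fails, we obtain a measurement that moves it closer to the unknown target.

## 1 Introduction

Suppose that we receive copies of an unknown $n$-qubit state $\rho$, and that $\mathcal C$ is a class of simple states. Write $F$ for fidelity and $\mathrm{opt}=\max_{\omega\in\mathcal C}F(\rho,\omega)$. *Agnostic tomography* [GIKL24] asks for a description of a state whose fidelity with $\rho$ is comparable to $\mathrm{opt}$. Nothing is assumed about $\rho$.

Two basic classes are well understood when $\rho$ belongs to the class exactly. States prepared by constant-depth circuits can be learned in polynomial time on the two-dimensional lattice [HLB+24], and on lattices of any fixed dimension [LL24, KKR24]. Fermionic Gaussian states, also called free-fermion states, can be learned from their covariance matrices [AG23, BMEL24]. These algorithms estimate local statistics to accuracy $1/\mathrm{poly}(n)$ and assemble a global state from them. Their guarantees therefore survive only inverse-polynomial noise.

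A laboratory state will usually be a constant distance from its ideal. For pure targets this is no obstacle to sample efficiency [BO21], but time-efficient agnostic algorithms are known for few classes:

- Stabilizer product states and stabilizer states were treated in [GIKL24, CGYZ24].
- Bakshi et al. [BBK+24] learn the closest pure product state in time $n^{\mathrm{poly}(1/\delta)}$. They also give an improper learner for matrix product states. It covers one-dimensional shallow circuits, but takes time $2^{O(n^{1-1/d})}$ on a $d$-dimensional lattice.
- Arulandhu et al. [ADKL25] learn products of mixed qubit states to trace distance $O(\epsilon\log(1/\epsilon))$ from an input at trace distance $\epsilon$.

To our knowledge, it has remained open whether shallow circuits in two or more dimensions can be learned in polynomial time under any constant amount of arbitrary noise. The same is true of mixed fermionic Gaussian states. Our knowledge of work from 2026 on these questions is incomplete.

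**Why Local Estimates Fall Short:** Let $\rho$ be the mixture of $|0\rangle^{\otimes n}$, with weight $1-\epsilon$, and $|+\rangle^{\otimes n}$. The top eigenvector of every one-qubit marginal is tilted by an angle $\Theta(\epsilon)$. The product of these eigenvectors has fidelity $e^{-\Theta(\epsilon^2n)}$ with $|0\rangle^{\otimes n}$. The same $\epsilon$ of noise has been charged $n$ times.

The Euclidean guarantees of robust mean estimation do not by themselves repair this. If each qubit, or fermionic mode, is independently excited with probability $\epsilon/\sqrt n$, then the vector of marginals is within $O(\epsilon)$ of that of the vacuum. The fidelity with the vacuum is nevertheless about $e^{-\epsilon\sqrt n}$. We need to control the *sum* of the probabilities of local errors.

**Our Results:** Place the qubits on a box in $\mathbb Z^d$. For $1\le t\le n$, let $\mathcal S_t$ be the class of states $U|0^n\rangle$, where $U$ is a depth-$t$ circuit of arbitrary nearest-neighbor two-qubit gates. The algorithms in the next two theorems succeed with probability at least $0.9$ and are not told $\mathrm{opt}$.

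**Theorem 1.1.** *Fix $d$, let $\mathcal C=\mathcal S_t$, and let $\delta\in(0,1/2)$.*

*(a) In time $(n/\delta)^{O(t^{d+1})}$ one can find a lattice circuit of depth $O(t)$, with $O(1)$ discarded ancillas per site, whose output $\sigma$ satisfies*
$$1-F(\rho,\sigma)\le C\,4^d\,(1-\mathrm{opt})+\delta ,$$
*where $C$ is an absolute constant.*

*(b) For fixed $t$, in time $n^{\mathrm{poly}(1/\delta)}$ one can find a description of a state $\sigma$ with $F(\rho,\sigma)\ge\mathrm{opt}-\delta$. The state can be prepared from its description in expected time $n^{\mathrm{poly}(1/\delta)}$.*

For polylogarithmic depth, part (a) runs in quasi-polynomial time and still tolerates constant noise.

**Theorem 1.2.** *(a) Let $\mathcal C$ be the class of all fermionic Gaussian states on $n$ modes, pure or mixed. In time $\mathrm{poly}(n,1/\delta)$ one can find $\sigma\in\mathcal C$ with $1-F(\rho,\sigma)\le C(1-\mathrm{opt})+\delta$.*

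*(b) For the class of pure fermionic Gaussian states, the conclusion of Theorem 1.1(b) holds.*

The same method handles mixed product states of any local dimension (Corollary 4.2).

The results have two limitations. The outputs in the parts (b) are improper, and the polynomial in the exponent is large. Also, the guarantees are in fidelity: for a mixed target at trace distance $\epsilon$, they give trace distance $O(\sqrt\epsilon)$ and not $O(\epsilon)$.

### 1.1 Approach and techniques

Jia, Kothari and Vempala [JKV23] met the same obstacle when robustly learning a parallelepiped. There the error is a sum over facets, and one outlier can lie beyond many facets. Their algorithm checks that the sets $S_i$ of points near or beyond the estimated facets have pairwise intersections not much larger than independence predicts. If so, the outliers are essentially divided among the facets and the total error is $O(\epsilon)$ [JKV23, Lemma 3.4]. If not, an oversized intersection consists largely of outliers and can be deleted.

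We keep this plan. The pairwise intersections determine the variance of every weighted count $\sum_i h_i\mathbf 1_{S_i}$. For independent sets, this variance is at most $\sum_i h_i^2\Pr[S_i]$. Quantum mechanically the right local basis is unknown, so the weights become a Hermitian matrix $h$, the count becomes an observable $H(h)$, and the probabilities become a positive semidefinite matrix $G$. Our certificate compares $\operatorname{Var}H(h)$ with $\operatorname{tr}(Gh^2)$ for all $h$ of operator norm at most one, through a semidefinite relaxation. Passing it bounds $\|\sqrt G-\sqrt{G^*}\|_F$, where $G^*$ belongs to the target. This is the distance that controls fidelity.

Deletion also needs a replacement, since coherent noise does not split $\rho$ into good and bad parts. We apply a weak measurement of the violated statistic and show that it decreases the Euclidean distance between purifications of the input and the target. At small fidelity we combine these measurements with a number of guesses that is independent of $n$.

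Several other ingredients are borrowed. Filtering by variance is due to [DKK+16], and bounded test vectors with a convex relaxation appear in the classical algorithm of [ADKL25]. Our treatment of small fidelity adapts ideas from list-decodable mean estimation [DKS18, DKK+21]. Postselecting on guessed tests to raise fidelity is the stabilizer bootstrapping of [CGYZ24]. The way we assemble a circuit from local inversions is due to Landau and Liu [LL24], following [HLB+24].

## 2 Preliminaries

### 2.1 Distances

Fidelity is $F(\rho,\omega)=\|\sqrt\rho\sqrt\omega\|_1^2$, and $F(\rho,\omega)\ge\operatorname{tr}\rho\omega$. By Uhlmann's theorem, $\sqrt F$ is the largest inner product between purifications. The function $\sqrt{1-F}$ is a metric and does not increase under channels [GLN05]. We identify a unit vector with its density matrix.

**Lemma 2.1.** *If $F=F(\rho,\omega)$ satisfies $(1-F)/F\le\theta$, then for every Hermitian $A$,*
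$$(\operatorname{tr}\rho A-\operatorname{tr}\omega A)^2\le2\theta\,(\operatorname{Var}_\rho A+\operatorname{Var}_\omega A).$$

*Proof.* Take purifications $r,w$ with $\langle w,r\rangle=\sqrt F$, and let $a,b$ be the means of $A$ in $r,w$. Then
$$(a-b)\sqrt F=\langle(A-b)w,r\rangle-\langle w,(A-a)r\rangle .$$
The vector $(A-b)w$ is orthogonal to $w$, so the first term has modulus at most $\sqrt{(1-F)\operatorname{Var}_\omega A}$. The second term is bounded in the same way. ∎

For positive semidefinite matrices define
$$\Delta(G,G')=\|\sqrt G-\sqrt{G'}\|_F^2 .$$
The Powers–Størmer inequality [PS70] states that $\Delta(G,G')\le\|G-G'\|_1$. The next lemma is proved in Section 7.

**Lemma 2.2.** *Let $G,G'\succeq0$ and $\Delta=\Delta(G,G')$.*

1. *If $0\preceq Z\preceq I$, then $|\sqrt{\operatorname{tr}GZ}-\sqrt{\operatorname{tr}G'Z}|\le\sqrt\Delta$.*
2. *There is a Hermitian $h$ with $h^2\preceq I$, $\operatorname{tr}(G-G')h=\Delta$ and $\operatorname{tr}(G+G')h^2\le\frac32\Delta$.*

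### 2.2 Filters

A *filter* is an operator $0\preceq K\preceq I$. Applied to $\rho$, it accepts with probability $\operatorname{tr}\rho K^2$ and leaves a state proportional to $K\rho K$.

**Lemma 2.3.** *Let $A_1,\dots,A_p$ be Hermitian operators given as sums of Pauli strings. Let $S=\sum_jA_j^2$ and $0<\eta\le1/(2\|S\|)$. Then $K=\cos\sqrt{2\eta S}$ is a filter with*
$$\tfrac{11}{12}\eta S\preceq I-K\preceq\eta S .$$
*It can be implemented to error $\xi$ in time polynomial in $n$, $1/\xi$, and the number and size of the coefficients of the operators $\sqrt\eta A_j$.*

*Proof.* The inequalities follow from $\frac{11}{24}x^2\le1-\cos x\le\frac12x^2$ on $[0,1]$. Add an ancilla and put $J=\sum_j(|j\rangle\langle0|+|0\rangle\langle j|)\otimes A_j$. Then $J^2(|0\rangle\otimes x)=|0\rangle\otimes Sx$, and odd powers of $J$ move the ancilla out of $|0\rangle$. Hence $\langle0|e^{-i\sqrt{2\eta}J}|0\rangle=K$. Simulate this evolution by a product formula [Llo96], and accept if the ancilla is still $|0\rangle$. ∎

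We call $K$ the *weak filter* of $S$. Filtered states are used only to estimate expectation values to inverse-polynomial accuracy, on fresh copies. We therefore absorb simulation errors into estimation errors and treat the filters as exact. Each estimate is repeated often enough for a union bound over the run. A run that exceeds its stated time bound is stopped with an arbitrary valid output.

## 3 Robustly Estimating a One-Body Matrix

A *one-body system of size $M$* is a real-linear map $h\mapsto H(h)$ from $m\times m$ Hermitian matrices to $n$-qubit observables, with $m,n\le M$, that has two properties:

- If $h\succeq0$, then $H(h)\succeq0$.
- For an orthonormal basis $(e_\alpha)$ of the Hermitian matrices, each $H(e_\alpha)$ is given as a sum of at most $M$ Pauli strings with total absolute coefficient at most $M$.

The *one-body matrix* $G(\rho)\succeq0$ is defined by $\operatorname{tr}G(\rho)h=\operatorname{tr}\rho H(h)$. We assume that we can project efficiently, in Frobenius norm, onto the convex set of all one-body matrices. In both of our applications this is an eigenvalue computation.

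We call a state $\omega$ *sub-Poissonian* if
$$\operatorname{Var}_\omega H(h)\le\operatorname{tr}G(\omega)h^2\quad\text{for all Hermitian }h.\tag{1}$$

**Theorem 3.1.** *Let $\omega$ be sub-Poissonian and $F(\rho,\omega)\ge1-\epsilon$, where $\epsilon\le1/200$ is unknown. Given copies of $\rho$, in time $\mathrm{poly}(M,1/\delta,1/\beta)$ one can find a one-body matrix $\widehat G$ such that, with probability at least $1-\beta$,*
$$\Delta(\widehat G,G(\omega))=O(\epsilon+\delta).$$

The certificate has parameters $\theta>0$ and $\Lambda\ge1$, and a threshold $T=\theta\Lambda^2$. A family $(h_j)$ of Hermitian matrices is *admissible* if $Z=\sum_jh_j^2\preceq I$. Its *value* at a state $\rho'$ is
$$\sum_j\operatorname{Var}_{\rho'}H(h_j)-\Lambda\operatorname{tr}G(\rho')Z .$$
Let $X(\rho')\ge0$ be the largest value of an admissible family.

**Lemma 3.2.** *Given copies of $\rho'$, in time $\mathrm{poly}(M,\Lambda,1/T)$ one can either certify that $X(\rho')\le4T$, or find an admissible family of value at least $\max(T,X(\rho')/2)$.*

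*Proof.* Write $h_j=\sum_\alpha w_{j\alpha}e_\alpha$ and $W=\sum_jw_jw_j^{\top}$. Admissible families correspond to real matrices $W\succeq0$ with $\sum W_{\alpha\alpha'}e_\alpha e_{\alpha'}\preceq I$. These satisfy $\operatorname{tr}W\le m$.

The value is linear in $W$. Its coefficients come from the first and second moments of the $H(e_\alpha)$, so Pauli measurements estimate it uniformly to within $T/4$. Solve the resulting semidefinite program to within $T/4$. If the estimated value of the solution is at most $3T$, then $X\le4T$. Otherwise factor $W$. The resulting family has true value at least $2T$ and at least $X-T$. ∎

We say that the check *passes* in the first case and *fails* in the second. Here is the algorithm for a known bound $\epsilon$.

**Algorithm 3.3.** Set $\theta=3\epsilon$, $\Lambda=120$ and $\eta=1/(8M^5)$. Maintain a list of filters, initially empty. Let $\rho'$ be the state of $\rho$ after all listed filters have accepted, in order.

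1. **Pairwise Check:** Run the check of Lemma 3.2 on $\rho'$.
2. **Update:** If it fails with family $(h_j)$, let $H_j=H(h_j)$ and $s=\sum_j\operatorname{Var}_{\rho'}H_j$. Find centers $c_j$ with $\sum_j(c_j-\operatorname{tr}\rho'H_j)^2\le s/100$. Append the weak filter of $S=\sum_j(H_j-c_j)^2$, and go to Step 1.
3. **Return:** If it passes, estimate $G(\rho')$, project onto the set of one-body matrices, and output the result.

We have $\|H_j\|\le M^2\|h_j\|_F$, and we clip $c_j$ to the same bound. Since $\sum_j\|h_j\|_F^2\le m$, we get $\|S\|\le4M^5$, so Lemma 2.3 applies.

The analysis has two parts. The first interprets the two outcomes of the check, and holds at every fidelity.

**Lemma 3.4.** *Let $\omega$ be sub-Poissonian, and suppose that $F=F(\rho',\omega)$ satisfies $(1-F)/F\le\theta$.*

1. *If the check passes, then $\Delta(G(\rho'),G(\omega))\le6\theta\Lambda$.*
2. *If it fails, then $s=\sum_j\operatorname{Var}_{\rho'}H_j$ and $v=\sum_j\operatorname{Var}_\omega H_j$ satisfy $s\ge T$ and $v\le12s/\Lambda$.*

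*Proof.* Let $\Delta=\Delta(G(\rho'),G(\omega))$ and $X=X(\rho')$, and take $h$ from Lemma 2.2(2). The means of $H(h)$ in the two states differ by $\Delta$. The single matrix $h$ is an admissible family, so (1) gives
$$\operatorname{Var}_{\rho'}H(h)+\operatorname{Var}_\omega H(h)\le X+\tfrac32\Lambda\Delta .$$
By Lemma 2.1, $\Delta^2\le3\theta\Lambda\Delta+2\theta X$, and therefore
$$\Delta\le3\theta\Lambda+\sqrt{2\theta X}.\tag{2}$$
Substituting $X\le4\theta\Lambda^2$ proves the first claim.

Suppose that the check fails. The value of the family is positive and at most $s$. Thus $s\ge\theta\Lambda^2$, $X\le2s$ and $\operatorname{tr}G(\rho')Z\le s/\Lambda$. Now (2) gives $\Delta\le5s/\Lambda$. By (1) and Lemma 2.2(1),
$$v\le\operatorname{tr}G(\omega)Z\le2\operatorname{tr}G(\rho')Z+2\Delta\le12s/\Lambda .\qquad∎$$

The second part takes the place of the classical statement that most deleted points are outliers. Fix purifications $r_0$ of $\rho$ and $w$ of $\omega$ with $\|r_0-w\|^2=2-2\sqrt{F(\rho,\omega)}\le2\epsilon$. If the filters are $K_1,K_2,\dots$, let $r_k=K_k\cdots K_1r_0$. The first $k$ filters accept with probability $\|r_k\|^2$, and $r_k/\|r_k\|$ purifies the resulting state $\rho'$.

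**Lemma 3.5.** *If $\|r_k-w\|^2\le2\epsilon$, then the hypothesis of Lemma 3.4 holds with $\theta=3\epsilon$. If the check then fails,*
$$\|r_{k+1}-w\|^2\le\|r_k-w\|^2-\eta T/6 .$$

*Proof.* Write $r=r_k$. We have $\|r\|\ge0.9$. The squared distance from $w$ to the line through $r$ is at most $2\epsilon$, so $F(\rho',\omega)\ge1-2\epsilon$. This gives the first claim.

Suppose that the check fails. Lemma 3.4 gives $v\le s/10$. By Lemma 2.1, the differences $\mu_j=\operatorname{tr}(\omega-\rho')H_j$ satisfy $\|\mu\|^2\le2\theta(s+v)\le0.033s$. Consequently
$$\operatorname{tr}\omega S\le v+2\|\mu\|^2+s/50\le s/5,\qquad\operatorname{tr}\rho'S\ge s .$$
Let $R=I-K_{k+1}$. By Lemma 2.3, $\operatorname{tr}\omega R\le\frac14\operatorname{tr}\rho'R$ and $0\preceq R\preceq I/2$.

Put $a=\langle r,Rr\rangle$, so that $a\ge0.81\operatorname{tr}\rho'R\ge\eta T/2$. Cauchy–Schwarz gives $|\langle w,Rr\rangle|\le\sqrt{a\operatorname{tr}\omega R}\le5a/9$, and also $\|Rr\|^2\le a/2$. Hence
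$$\|r-Rr-w\|^2-\|r-w\|^2\le-2a+\tfrac{10}9a+\tfrac12a\le-a/3 .\qquad∎$$

*Proof of Theorem 3.1.* First suppose that $\epsilon>0$ is known. By Lemma 3.5 and induction, $\|r_k-w\|^2\le2\epsilon$ throughout. There are at most $12\epsilon/(\eta T)\le8M^5$ updates, and the filters jointly accept with probability at least $0.81$. So the running time is $\mathrm{poly}(M,1/\epsilon,1/\beta)$.

When the check passes, Lemma 3.4 applies. By the Powers–Størmer inequality, an inverse-polynomially accurate final estimate satisfies $\Delta(\widehat G,G(\omega))\le7\theta\Lambda=C_0\epsilon$, where $C_0=2520$.

If $\epsilon$ is unknown, assume $\delta\le1/200$ and run the algorithm for each $\epsilon_i=2^{-i}/200\ge\delta$, obtaining $\widehat G_i$. Output $\widehat G_i$ for the largest $i$ such that $\Delta(\widehat G_i,\widehat G_j)\le4C_0\epsilon_j$ for all $j\le i$. Since $\sqrt\Delta$ is a metric, the largest index $i^*$ with $\epsilon_{i^*}\ge\epsilon$ qualifies. The output therefore has error at most $9C_0\epsilon_{i^*}\le18C_0\max(\epsilon,\delta)$. ∎

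## 4 Shallow Circuits

This section proves Theorem 1.1(a). We estimate the marginals of well-separated blocks, and then assemble a circuit from them.

### 4.1 Disjoint blocks

Let $B_1,\dots,B_p$ be disjoint sets of at most $k$ qubits each. Consider matrices on $\bigoplus_a\mathbb C^{2^{|B_a|}}$. Define $H(h)=\sum_ah_{aa}$, where the diagonal block $h_{aa}$ acts on $B_a$. This is a one-body system of size $\mathrm{poly}(n,2^k)$, and $G(\rho)=\bigoplus_a\rho_{B_a}$.

**Lemma 4.1.** *If $\omega_{B_aB_b}=\omega_{B_a}\otimes\omega_{B_b}$ for all $a\ne b$, then $\omega$ is sub-Poissonian.*

*Proof.* The summands of $H(h)$ are uncorrelated, and $(h_{aa})^2\preceq(h^2)_{aa}$. Thus $\operatorname{Var}_\omega H(h)\le\sum_a\operatorname{tr}\omega_{B_a}(h_{aa})^2\le\operatorname{tr}G(\omega)h^2$. ∎

**Corollary 4.2.** *Let $\mathcal C$ be the class of mixed product states over a given partition into blocks of at most $k$ qubits. In time $\mathrm{poly}(n,2^k,1/\delta)$ one can find $\sigma\in\mathcal C$ with $1-F(\rho,\sigma)\le C(1-\mathrm{opt})+\delta$, where $C$ is an absolute constant.*

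*Proof.* We may assume that $1-\mathrm{opt}\le1/200$. Apply Theorem 3.1 to an optimal $\omega=\bigotimes\omega_a$, and let $\sigma$ be the product of the blocks $\sigma_a$ of $\widehat G$. We have $\sqrt{F(\omega_a,\sigma_a)}\ge\operatorname{tr}\sqrt{\omega_a}\sqrt{\sigma_a}=1-\Delta(\omega_a,\sigma_a)/2$. Hence $F(\omega,\sigma)\ge1-\Delta(\widehat G,G(\omega))$. The triangle inequality for $\sqrt{1-F}$ and a rescaling of $\delta$ finish the proof. ∎

### 4.2 Assembling the circuit

Let $\psi=U|0^n\rangle$ attain $\mathrm{opt}$. Distances on the lattice are in $\ell_\infty$. Put $L=2^d$ and $b=4tL$.

For $u\in\{0,1\}^d$, the *cubes of color $u$* are the nonempty intersections of the box with the sets $2bu+4bz+[0,3b)^d$, for $z\in\mathbb Z^d$. Let $A^+$ be the set of sites within distance $t$ of a cube $A$. We use two facts.

- **(P1)** For cubes of one color, the blocks $A^+$ are more than $2t$ apart. Their light cones are disjoint, so $\psi$ satisfies the hypothesis of Lemma 4.1 for these blocks.
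- **(P2)** For every site, some cube contains all sites within distance $b/2$ of it. Indeed, the intervals $[b/2,5b/2)+2b\mathbb Z$ cover $\mathbb Z$.

For a depth-$t$ circuit $V$ on $A^+$, define the projector and error
$$\Pi_V=I-V^\dagger\big(|0\rangle\langle0|_A\otimes I\big)V,\qquad e(V)=\langle\psi|\Pi_V|\psi\rangle .$$
Some $V$ has $e(V)=0$: keep the gates of $U^\dagger$ in the backward light cone of $A$.

**Algorithm 4.3.**

1. **Estimate:** For each color, run Theorem 3.1 on the blocks $A^+$ to obtain matrices $\hat\sigma_A$.
2. **Invert Locally:** For each cube, find $V_A$ minimizing $\operatorname{tr}\hat\sigma_A\Pi_V$ over a $\sqrt{\delta/n}$-net, in operator norm, of the depth-$t$ circuits on $A^+$.
3. **Return:** Let $\mathcal R_A$ be the channel that applies $V_A$, resets $A$ to $|0\rangle$, and applies $V_A^\dagger$. Let $\mathcal R$ apply all of these channels, one color at a time. Output the circuit for $\sigma=\mathcal R(|0^n\rangle)$.

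A reset is a swap with a fresh ancilla at the same site. So the circuit has depth $L(2t+1)$ and at most $L$ ancillas per site.

Write $e_A=e(V_A)$ and $\Delta_A=\Delta(\hat\sigma_A,\psi_{A^+})$. The net contains a circuit with error at most $\delta/n$. Applying Lemma 2.2(1) to this circuit and to $V_A$ gives $\sqrt{e_A}\le2\sqrt{\Delta_A}+\sqrt{\delta/n}$, so
$$e_A\le8\Delta_A+2\delta/n.\tag{3}$$

The next lemma is the observation of Landau and Liu [LL24].

**Lemma 4.4.** *The output of $\mathcal R$ does not depend on its input.*

*Proof.* Regard a reset as ending a wire and starting a new one. A path along wires from an input site $x$ passes through at most $2tL=b/2$ gates, so it stays within distance $b/2$ of $x$. By (P2), it is inside some cube when that cube is reset, unless it has already ended. Hence no input wire lies in the backward light cone of the output. ∎

**Lemma 4.5.** *Let $\mathcal N$ apply $\mathcal R_A$ for each $A$ in a set $\mathcal A$ of cubes of one color. Then $1-F(\mathcal N(\psi),\psi)\le2\sum_{A\in\mathcal A}e_A$.*

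*Proof.* Let $\psi'=\bigotimes_{A\in\mathcal A}V_A\,\psi$, and let $\Pi_0$ project all these cubes onto $|0\rangle$. By a union bound, $p=\langle\psi'|\Pi_0|\psi'\rangle\ge1-\sum e_A$. Since $\Pi_0$ is a Kraus operator of the reset, the fidelity is at least $p^2$. ∎

*Proof of Theorem 1.1(a).* Let $\epsilon=1-\mathrm{opt}$. The claim is trivial for $\epsilon>1/200$. Otherwise, (P1), Theorem 3.1 and (3) show that $\sum_Ae_A=O(\epsilon+\delta)$ for each color.

By Lemma 4.4, $\sigma=\mathcal R(\psi)$. By Lemma 4.5, each color moves $\psi$ by $O(\sqrt{\epsilon+\delta})$ in the metric $\sqrt{1-F}$. Contractivity and the triangle inequality give
$$\sqrt{1-F(\rho,\sigma)}\le\sqrt\epsilon+O\big(L\sqrt{\epsilon+\delta}\big).$$
Square this and rescale $\delta$. Each block has $O(t^d)$ qubits and each local circuit has $O(t^{d+1})$ gates. The nets therefore have size $(n/\delta)^{O(t^{d+1})}$, and the running time has the same form. ∎

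## 5 Free Fermions

This section proves Theorem 1.2(a). Let $\gamma_1,\dots,\gamma_{2n}$ be the Jordan–Wigner Majorana operators. They are Pauli strings with $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$. For any state, the matrix $Q_{ab}=\frac12\operatorname{tr}\rho\gamma_b\gamma_a$ satisfies
$$0\preceq Q\preceq I,\qquad\overline Q=I-Q.\tag{4}$$

We use the following standard facts [Bra05]. Each $Q$ satisfying (4) belongs to a unique Gaussian state, which can be prepared efficiently and is pure exactly when $Q$ is a projection. The restriction of a Gaussian state to its first modes is Gaussian. Gaussian states obey Wick's formula
$$\langle\gamma_a\gamma_b\gamma_c\gamma_e\rangle=\langle\gamma_a\gamma_b\rangle\langle\gamma_c\gamma_e\rangle-\langle\gamma_a\gamma_c\rangle\langle\gamma_b\gamma_e\rangle+\langle\gamma_a\gamma_e\rangle\langle\gamma_b\gamma_c\rangle .$$

Define $H(h)=\frac14\sum_{a,b}h_{ab}\gamma_a\gamma_b$. With $\gamma(x)=\sum_ax_a\gamma_a$, we have $H(xx^\dagger)=\frac14\gamma(x)\gamma(x)^\dagger\succeq0$. So this is a one-body system of size $O(n)$, with $G=Q/2$.

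**Lemma 5.1.** *Every Gaussian state is sub-Poissonian.*

*Proof.* Let $B=\sqrt Q\,h\sqrt{\overline Q}$. By Wick's formula,
$$\operatorname{Var}H(h)=\tfrac14\big(\operatorname{tr}h\overline QhQ-\operatorname{tr}h\overline Q\,\overline hQ\big)=\tfrac14\big(\operatorname{tr}BB^\dagger-\operatorname{tr}B\overline B\big)\le\tfrac12\|B\|_F^2 .$$
Since $\overline Q\preceq I$, this is at most $\frac12\operatorname{tr}Qh^2$. ∎

Let $P$ be a projection satisfying (4), and let $(x_j)$ be an orthonormal basis of $\ker P$. The vectors $\overline{x_j}$ lie in the range of $P$. Hence the operators $f_j^\dagger=\gamma(x_j)/\sqrt2$ form a complete set of fermionic creation operators. In any state with matrix $Q$, the number operator $N_P=\sum_jf_j^\dagger f_j=2H(I-P)$ has expectation
$$\langle N_P\rangle=\operatorname{tr}Q(I-P).\tag{5}$$
Its spectrum consists of nonnegative integers, and its kernel is spanned by the pure Gaussian state with matrix $P$.

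The next lemma is a finite form of the quasi-equivalence criterion of Powers–Størmer and Araki [PS70, Ara70], and uses their purification.

**Lemma 5.2.** *For Gaussian states $\omega$ and $\sigma$, we have $1-F(\omega,\sigma)\le4\Delta(G(\omega),G(\sigma))$.*

*Proof.* Let $Q,Q'$ be their matrices. Set
$$V=\begin{pmatrix}\sqrt Q\\ i\sqrt{I-Q}\end{pmatrix},\qquad P=VV^\dagger,$$
and define $V',P'$ likewise. Then $V$ is an isometry. Since $\sqrt{Q(I-Q)}$ is real, the projection $P$ satisfies (4). So $P$ and $P'$ describe pure Gaussian states on $2n$ modes that purify $\omega$ and $\sigma$. By Markov's inequality and (5),
$$1-F\le\operatorname{tr}P'(I-P)=\|(I-P)(V'-V)\|_F^2\le\|V'-V\|_F^2=2\Delta(Q,Q').$$
Finally, $\Delta(Q,Q')=2\Delta(G(\omega),G(\sigma))$. ∎

*Proof of Theorem 1.2(a).* Let $\omega$ attain $\mathrm{opt}$. We may assume that $\epsilon=1-\mathrm{opt}\le1/200$. By Lemma 5.1, Theorem 3.1 applies. Output the Gaussian state $\sigma$ with matrix $2\widehat G$. Lemma 5.2 gives $1-F(\omega,\sigma)=O(\epsilon+\delta)$. Apply the triangle inequality and rescale $\delta$. ∎

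## 6 General Case

We now allow arbitrary fidelity and prove the parts (b). Three propositions are needed. The first estimates the one-body matrix with an error that is large but independent of $n$.

**Proposition 6.1.** *Let $\omega$ be sub-Poissonian and $F(\rho,\omega)\ge\tau$, where $\tau\le10^{-3}$ is given. There is an algorithm running in time $\mathrm{poly}(M,1/\tau)$ that, with probability at least $\exp(-O(\tau^{-1}\log^2(1/\tau)))$, outputs a one-body matrix $\widehat G$ with $\Delta(\widehat G,G(\omega))\le7\tau^{-14}$.*

Such an estimate yields a *reference*: a state $\sigma_0$ and at most $N$ unitaries $U_j$, all given by polynomial-size circuits. We say that the reference *reaches* a pure state $\psi$ if, for a purification $\Phi$ of $\sigma_0$, there are a unit vector $\chi$ and an operator $O=\sum_jc_jU_j$ with
$$\|c\|_2^2\le N,\qquad\|O\Phi-\psi\otimes\chi\|\le\delta/20 .$$

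**Proposition 6.2.** *Let $E\ge1$. A reference that reaches $\psi$, with $N=n^{O(E/\delta^2)}$, can be computed in time $\mathrm{poly}(N)$ from either of the following:*

1. *for a pure Gaussian $\psi$, a one-body matrix with $\Delta(\widehat G,G(\psi))\le E$;*
2. *for $\psi\in\mathcal S_t$ with $d,t$ fixed, matrices $\hat\sigma_A$ for all cubes with $\sum_A\Delta_A\le E$.*

**Proposition 6.3.** *Given any reference and copies of $\rho$, in time $\mathrm{poly}(n,N,1/\delta)$ one can compute a number $\hat f$ with these properties. If the reference reaches $\psi$, then $\hat f\ge F(\rho,\psi)-\delta/2$. If $\hat f\ge\delta/2$, one also obtains a state $\sigma$ with $F(\rho,\sigma)\ge\hat f-\delta/9$, preparable in expected time $\mathrm{poly}(n,N,1/\delta)$.*

*Proof of Theorems 1.1(b) and 1.2(b).* Let $\psi$ attain $\mathrm{opt}$. If $\mathrm{opt}<\delta$, any output will do, so assume otherwise. Set $\tau=\min(\delta,10^{-3})$ and $E=7L\tau^{-14}$, with $L=1$ for fermions.

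One trial runs Proposition 6.1, once per color in the case of circuits. It then builds a reference by Proposition 6.2 and applies Proposition 6.3. With probability at least $\exp(-\mathrm{poly}(1/\delta))$, the reference reaches $\psi$.

Run $\exp(\mathrm{poly}(1/\delta))$ trials and output the state with the largest $\hat f$. With probability at least $0.9$, this value is at least $\mathrm{opt}-\delta/2\ge\delta/2$ and the state has fidelity at least $\mathrm{opt}-\delta$. ∎

### 6.1 Proof of Proposition 6.1

The mean of an observable in $\rho'$ may now be far from its mean in $\omega$, so we must sometimes guess where to center a filter.

**Algorithm 6.4.** Run Algorithm 3.3 with $\theta=1/\tau$ and $\Lambda=\tau^{-13}$, and replace its Update step as follows. Estimate the symmetrized covariance matrix $\Sigma$ of the $H_j$ in $\rho'$ accurately enough to do one of two things: certify that $\|\Sigma\|\le2\tau^3s$, or find a unit vector $x$ with $x^\top\Sigma x\ge\tau^3s/2$.

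1. **Spread Variance:** In the first case, append the weak filter of $S=\sum_j(H_j-c_j)^2$, with centers satisfying $\sum_j(c_j-\operatorname{tr}\rho'H_j)^2\le\tau^3s$.
2. **One Large Direction:** In the second case, let $A$ be a multiple of $\sum_jx_jH_j$ with $\operatorname{Var}_{\rho'}A\in[1/2,2]$. Estimate $\operatorname{tr}\rho'A$ to within $1$, and take a grid of spacing $\tau^5$ and radius $3/\sqrt\tau$ around the estimate. For each grid point $c$, let
$$K_c=\cos^\nu\big(u(A-c)\big),\qquad\text{where } u\|A-c\|\le1\text{ and }\nu u^2=\tau^{-4}.$$
Estimate each rejection probability $z_c=1-\operatorname{tr}\rho'K_c^2$ to within $\tau/16$.
   - (a) If some estimate is at most $\tau/8$, append the weak filter of $S=(A-c)^2$ for that $c$.
   - (b) Otherwise choose $c$ uniformly from the grid and append $K_c$.

We can take $1/\eta$ and the integer $\nu$ to be $\mathrm{poly}(M/\tau)$. The filter $K_c$ is a product of $\nu$ weak filters. It satisfies
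$$I-K_c\preceq\tau^{-4}(A-c)^2,\qquad K_c^2\preceq\exp\big(-\tau^{-4}(A-c)^2\big).\tag{6}$$

Choose purifications with $\langle w,r_0\rangle\ge\sqrt\tau$. Let $r$ be the current unnormalized vector, as in Section 3, and let $a=\operatorname{Re}\langle w,r\rangle$. We maintain the invariant
$$a\ge\sqrt{\tau\|r\|}.\tag{7}$$
Since $a\le\|r\|\le1$, it implies $\|r\|\ge\tau$ and $a\ge\sqrt\tau\|r\|$. Thus the filters jointly accept with probability at least $\tau^2$. Also $F(\rho',\omega)\ge\tau$, so Lemma 3.4 applies.

**Lemma 6.5.** *Let $K=I-R$ be a filter and $p=\operatorname{tr}\rho'R$. If $\operatorname{tr}\omega R\le\tau p/16$, then applying $K$ preserves (7) and multiplies $\|r\|^2$ by at most $1-p$.*

*Proof.* The second claim follows from $K^2\preceq K$. For the first, Cauchy–Schwarz gives
$$|\langle w,Rr\rangle|\le\|r\|\sqrt{p\operatorname{tr}\omega R}\le\sqrt\tau\|r\|p/4\le ap/4 .$$
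The new overlap $a'$ is therefore positive, and $a'^4\ge(1-p/4)^4a^4\ge(1-p)\tau^2\|r\|^2\ge\tau^2\|Kr\|^2$. ∎

By Lemma 2.3, the weak filter of $S$ satisfies this hypothesis whenever
$$\operatorname{tr}\omega S\le11\tau^2\operatorname{tr}\rho'S.\tag{8}$$

*Proof of Proposition 6.1.* Assume that (7) holds and the check fails. By Lemma 3.4, $v\le\tau^{12}s$. We examine the three updates.

*Step 1.* Let $\mu_j=\operatorname{tr}(\omega-\rho')H_j$. If $\mu\neq0$, apply Lemma 2.1 to $\sum_j\mu_jH_j/\|\mu\|$. This gives $\|\mu\|^2\le2\theta(\|\Sigma\|+v)\le5\tau^2s$. Hence $\operatorname{tr}\omega S\le v+2\|\mu\|^2+2\tau^3s\le11\tau^2s$, and (8) holds.

*Step 2(a).* Throughout Step 2, we have $\operatorname{Var}_\omega A\le2\tau^9\operatorname{Var}_{\rho'}A\le4\tau^9$. Write $a^*=\operatorname{tr}\omega A$.

The chosen point has $z_c\le\tau/4$. Let $\hat r=r/\|r\|$. Since $(I-K_c)^2\preceq I-K_c^2$, we have $\|\hat r-K_c\hat r\|\le\sqrt\tau/2$. Thus $|\langle K_cw,\hat r\rangle|\ge\sqrt\tau/2$, and so $\operatorname{tr}\omega K_c^2\ge\tau/4$.

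By (6), a measurement of $A$ in $\omega$ lands within $\tau$ of $c$ with probability at least $\tau/4-e^{-1/\tau^2}\ge\tau/8$. By Chebyshev's inequality, it lands within $\tau$ of $a^*$ except with probability $4\tau^7$. Therefore $|c-a^*|\le2\tau$ and $\operatorname{tr}\omega S\le5\tau^2$. As $\operatorname{tr}\rho'S\ge1/2$, (8) holds.

*Step 2(b).* By Lemma 2.1, $|a^*-\operatorname{tr}\rho'A|\le2.1/\sqrt\tau$. So some grid point $c$ is within $\tau^5$ of $a^*$, and we choose it with probability at least $\tau^6$. Call this a *correct guess*. For this point, (6) gives $\operatorname{tr}\omega(I-K_c)\le5\tau^5$. On the other hand, $p=\operatorname{tr}\rho'(I-K_c)\ge z_c/2\ge\tau/32$. So Lemma 6.5 applies.

As long as all guesses are correct, (7) is preserved and $\|r\|^2\ge\tau^2$. Each weak filter multiplies $\|r\|^2$ by at most $1-1/\mathrm{poly}(M/\tau)$, and each guess multiplies it by at most $1-\tau/32$. There are therefore polynomially many updates, of which at most $64\tau^{-1}\ln(1/\tau)$ are guesses. This gives the stated success probability.

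When the check passes, Lemma 3.4 bounds the error of $G(\rho')$ by $6\theta\Lambda=6\tau^{-14}$. A sufficiently accurate estimate of $G(\rho')$ has error at most $7\tau^{-14}$. ∎

### 6.2 Proof of Proposition 6.2

*Gaussian states.* Let $P_\psi$ be the matrix of $\psi$ and $\widehat Q=2\widehat G$. Both have norm at most one, so
$$\|\widehat Q-P_\psi\|_F\le2\big\|\sqrt{\widehat Q}-P_\psi\big\|_F\le2\sqrt{2E}.$$
The matrix $\widehat Q$ has an eigenbasis of conjugate pairs, with eigenvalues $p_j$ and $1-p_j$. Round each pair to $\{0,1\}$. This gives a projection $P$ that satisfies (4) and is nearest to $\widehat Q$.

By (5), $\langle\psi|N_P|\psi\rangle=\frac12\|P-P_\psi\|_F^2\le16E$. By Markov's inequality, $\psi$ is within $\delta/20$ of its projection onto $N_P\le\kappa$, where $\kappa=6400E/\delta^2$.

Let $\sigma_0$ be the Gaussian state of $P$. Let the $U_j$ be the ordered products of at most $\kappa$ distinct unitaries $f_i+f_i^\dagger$. They map $\sigma_0$ to an orthonormal basis of the subspace $N_P\le\kappa$. Hence the reference reaches $\psi$, with $\|c\|_2\le1$.

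*Shallow circuits.* Here constants may depend on $d$ and $t$. Run Steps 2 and 3 of Algorithm 4.3, and call the output $\sigma_0$. By (3), $\sum_Ae_A=O(E)$.

The projectors $q_i=U|1\rangle\langle1|_iU^\dagger$ commute, annihilate $\psi$, and act within distance $t$ of $i$. Let $x\in\{0,1\}^n$ be the outcome of measuring them in $\sigma_0$. Put $p_i=\Pr[x_i=1]$ and $E'=\sum_ip_i$.

We first show that $E'=O(E)$. Recall that $\sigma_0=\mathcal R(\psi)$, and propagate $q_i$ backward through the $L$ colors. A channel $\mathcal R_A$ has no effect if $A^+$ misses the current support. So $p_i=\operatorname{tr}q_i\mathcal R_i(\psi)$, where $\mathcal R_i$ is a composition of $O(1)$ channels $\mathcal R_A$ within distance $O(1)$ of $i$. By Lemma 4.5 and the triangle inequality,
$$p_i\le1-F(\mathcal R_i(\psi),\psi)\le O(1)\sum_{A\text{ in }\mathcal R_i}e_A .$$
Each cube occurs for $O(1)$ sites, so $E'=O(E)$.

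Next we find one outcome whose probability is bounded below independently of $n$. The state $\sigma_0$ comes from a constant-depth circuit. Hence the bits $x_i$ have a dependency graph of degree less than some constant $g$. Let $B=\{i:p_i>1/(4g)\}$, so that $|B|\le4gE'$.

The Lovász local lemma [AS16] states that if $p_i\le y_i\prod_{j\sim i}(1-y_j)$ for numbers $y_i\in[0,1)$, then none of the events occurs with probability at least $\prod_i(1-y_i)$. Apply it to the events $x_i=1$ for $i\notin B$, with $y_i=2p_i$. It shows that $x$ vanishes outside $B$ with probability at least $e^{-4E'}$. So some string $z$ supported in $B$ has probability
$$\alpha\ge2^{-|B|}e^{-4E'}=e^{-O(E)}.$$

Finally we approximate the map that selects this outcome and corrects it. Let $\Pi_z$ be the projector onto $x_B=z_B$. Let $X_z=\prod_{i:z_i=1}UX_iU^\dagger$, where $X_i$ is the bit flip at site $i$, and let $N'=\sum_{i\notin B}q_i$. Define
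$$O=\alpha^{-1/2}X_z\Pi_z\sum_{j=0}^{\kappa}(-1)^j\binom{N'}j .$$
If the sum were replaced by the projector onto $N'=0$, this operator would map $\Phi$ exactly to a unit vector $\psi\otimes\chi$. The sum equals $1$ at $N'=0$. Elsewhere its modulus is $\binom{N'-1}{\kappa}\le2^{-\kappa}3^{N'}$.

Split the bits into $g$ classes of mutually independent bits. Hölder's inequality gives $\mathbb E\,9^{N'}\le\exp(9^gE')$. Hence
$$\|O\Phi-\psi\otimes\chi\|^2\le\alpha^{-1}4^{-\kappa}\exp(9^gE'),$$
which is at most $\delta^2/400$ for some $\kappa=O(E+\log(1/\delta))$.

The operator $O$ is a combination of Pauli strings of weight $O(\kappa+|B|)=O(E/\delta^2)$. Its coefficients satisfy $\|c\|_2\le\|O\|\le\alpha^{-1/2}n^\kappa$. Taking the $U_j$ to be all Pauli strings up to this weight completes the proof. ∎

### 6.3 Proof of Proposition 6.3

Define matrices
$$\mathsf A_{ij}=\operatorname{tr}\rho\,U_j\sigma_0U_i^\dagger,\qquad\mathsf B_{ij}=\operatorname{tr}U_j\sigma_0U_i^\dagger ,$$
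so that $0\preceq\mathsf A\preceq\mathsf B$. The entry $\mathsf A_{ij}$ is the expectation of the unitary $\mathrm{SWAP}\cdot(U_i^\dagger\otimes U_j)$ in $\rho\otimes\sigma_0$. The entry $\mathsf B_{ij}$ is the expectation of $U_i^\dagger U_j$ in $\sigma_0$. Both can be estimated by Hadamard tests.

Put $\xi=\delta/(20N)$ and
$$f(c)=\frac{c^\dagger\mathsf Ac}{c^\dagger\mathsf Bc+\xi\|c\|_2^2}.$$
Compute Hermitian estimates of $\mathsf A$ and $\mathsf B$ with operator-norm error at most $\xi\delta/20$. They change the numerator and the denominator by at most $\delta/20$ times the denominator, and so change $f$ by at most $\delta/9$. Let $\hat f$ be the maximum of the estimated ratio, which is a generalized eigenvalue.

If the reference reaches $\psi$, the corresponding vector $c$ has numerator at least $F(\rho,\psi)-\delta/10$ and denominator at most $1+\delta/6$. Hence $\hat f\ge F(\rho,\psi)-\delta/2$.

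Now suppose that $\hat f\ge\delta/2$. Let $c$ be the maximizer, $O=\sum_jc_jU_j$, and $\sigma=O\sigma_0O^\dagger/c^\dagger\mathsf Bc$. Then
$$F(\rho,\sigma)\ge\operatorname{tr}\rho\sigma\ge f(c)\ge\hat f-\delta/9\ge\delta/3 .$$
In particular, $c^\dagger\mathsf Bc\ge c^\dagger\mathsf Ac\ge\xi\delta\|c\|_2^2/3$. The linear-combination-of-unitaries circuit [CW12] prepares $\sigma$ with heralded success probability $c^\dagger\mathsf Bc/\|c\|_1^2\ge\xi\delta/(3N)$. ∎

## 7 A Bounded Test for Two Positive Matrices

*Proof of Lemma 2.2.* For the first claim, note that $\sqrt{\operatorname{tr}GZ}=\|\sqrt G\sqrt Z\|_F$, and apply the triangle inequality.

For the second, let $X=\sqrt G-\sqrt{G'}$ and $Y=\sqrt G+\sqrt{G'}$. Then
$$-Y\preceq X\preceq Y,\qquad G-G'=\tfrac12(XY+YX),\qquad G+G'=\tfrac12(X^2+Y^2).$$
All these matrices vanish on $\ker Y$, so we may assume that $Y\succ0$. Define
$$h=2\int_0^\infty e^{-sY}Xe^{-sY}\,ds .$$
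Replacing $X$ by $\pm Y$ in the integral gives $\pm I$, so $-I\preceq h\preceq I$.

In an eigenbasis of $Y$, with eigenvalues $y_a$, we have $h_{ab}=2X_{ab}/(y_a+y_b)$. Thus $Yh+hY=2X$, and $\operatorname{tr}(G-G')h=\operatorname{tr}X^2=\Delta$. Moreover $\operatorname{tr}X^2h^2\le\Delta$, and
$$\operatorname{tr}Y^2h^2=\sum_{a,b}\frac{2(y_a^2+y_b^2)}{(y_a+y_b)^2}|X_{ab}|^2\le2\Delta .$$
Averaging the last two bounds gives $\operatorname{tr}(G+G')h^2\le\frac32\Delta$. ∎
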